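\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\may}{\mathsf{May}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\hc}{r_\mathrm{hc}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Condensation and the radii of convergence\\ of the Mayer and virial series at low temperature}
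\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Jansen's conjectures on the low-temperature radii of convergence of the Mayer and virial series for attractive pair potentials of finite range. In dimension $d\geq2$ we prove all of them for a dense class of potentials, those with a hard core and a sufficiently wide attractive tail. To do so we show that these systems have a first-order phase transition; this part includes hard spheres with a wide square well. In dimension one the conjectures on the two radii hold for all potentials, while the conjecture on the density reached by the Mayer series is false. For all potentials and dimensions, the conjectured radii are correct when the whole Gibbs state is expanded.
\end{abstract}

\section{Introduction}

A lower bound on a radius of convergence comes from estimating coefficients. An upper bound asks for a singularity, and for a continuum gas with attractive forces singularities are hard to find.

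Jansen~\cite{jansen} showed that at low temperature the $k$-th Mayer coefficient behaves like $\exp(-\beta E_k)$, with $E_k$ the ground state energy of $k$ particles. From this she predicted the exponential rates, as $\beta\to\infty$, of four quantities: the radii of convergence of the Mayer and virial series, the largest density reached by the Mayer series, and the density of saturated gas. She proved the four lower bounds. She proved matching upper bounds for the \emph{finite volume} Mayer series, and for the virial series when the gas becomes polyatomic before it condenses and the molecule size at this cross-over is unique. The later results known to us, in particular~\cite{py,procacci}, sharpen the lower bounds.

In dimension $d\geq 2$ the missing singularity is expected to be condensation. Proving that it occurs for a pair potential such as a hard core with a square well is an old problem~\cite{lmp,hjlp}. Continuum phase transitions are known in the limit of infinite range~\cite{lp}, for the Widom-Rowlinson model~\cite{ruelle-wr}, for long-range forces in one dimension~\cite{johansson}, for Kac potentials with four-body repulsion~\cite{lmp}, and for saturated interactions~\cite{dr}. They were recently obtained for specially constructed radial potentials with decaying tails in $d=3$~\cite{oai}. Closest to our setting is the work of He, Jauslin, Lebowitz and Peled~\cite{hjlp}. They modify the Kac pair potential along a fixed grid of boxes, which makes it reflection positive but no longer translation invariant. We know of no earlier proof for one species of particles in $\R^d$ with a stable, translation invariant pair potential of finite range.\\

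The results are stated in Sect.~\ref{sec:results} and proven in Sects.~\ref{sec:general}--\ref{sec:jump}. Theorem~\ref{thm:cond} establishes condensation for potentials with a hard core and a wide attractive tail of finite range. Theorem~\ref{thm:conj} deduces all four predictions for these potentials. Theorem~\ref{thm:oned} decides the conjectures in dimension one. Theorem~\ref{thm:general} holds for all potentials: it removes Jansen's uniqueness condition and determines the radii for the expansions of the infinite volume state. For an arbitrary potential in $d\geq2$, the conjectures in their original form remain open.

The proof of condensation uses the coarse-graining of~\cite{lp,lmp} and contours in the tradition of Pirogov-Sinai theory~\cite{zahradnik}. Unlike that theory, it needs no expansion of the dense phase. If both phases are present in the Gibbs measure, we cut the dense regions out of independent samples and patch them together until they fill space, and we do the same with the dilute regions. The seams cost less than the interfaces that have been removed, so the variational principle forces long interfaces to be rare. The patching is an instance of Matheron's dead leaves model~\cite{matheron}, and its entropy is estimated as in the proof of Shearer's inequality~\cite{shearer}. Exchanging pieces of independent samples is also the idea behind cluster swapping~\cite{sheffield}.

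\section{Setting}

Let $U(\omega)=\sum_{\{u,u'\}\subset\omega}v(|u-u'|)$ be the energy of a finite set $\omega\subset\R^d$. Let $E_k$ be its infimum over $k$-point sets, and $e_\infty:=\inf_k E_k/k=\lim_k E_k/k$. The following are the minimal assumptions of~\cite{jansen}.

\begin{assumption}[Attractive potential]\label{ass:min}
The potential is stable, $e_\infty>-\infty$. For some $\hc\geq0$ it is infinite on $[0,\hc)$, finite on $(\hc,\infty)$, and continuous from $[\hc,\infty)$ to $\R\cup\{\infty\}$. It vanishes on $[b,\infty)$ and is negative on some interval $(b-\delta,b)$.
\end{assumption}

Write $\Xi_\Lambda(z)$ for the grand-canonical partition function, $p(\beta,\mu)$ for the pressure at activity $z=e^{\beta\mu}$, and $f(\beta,\rho)$ for the free energy, its Legendre transform. The density is $\rho(\beta,\mu)=\partial_\mu p$ where this derivative exists. Stability gives
\begin{equation}\label{eq:stab}
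 |\Xi_\Lambda(z)|\leq\exp\bigl(|\Lambda|\,|z|e^{-\beta e_\infty}\bigr),\qquad 0\leq\beta p(\beta,\mu)\leq e^{\beta(\mu-e_\infty)}.
\end{equation}
The Mayer and virial expansions are
\[
 \beta p=P(z):=\sum_{k\geq1}b_kz^k,\qquad \beta f=\rho(\log\rho-1)-\sum_{n\geq2}d_n\rho^n .
\]
Set $\rho(z):=zP'(z)$ and $g(\rho):=-\sum_n nd_n\rho^{n-1}$. Near the origin the inverse of $\rho(z)$ is $\zeta(\rho):=\rho e^{g(\rho)}$, and $P(\zeta(\rho))$ equals
\begin{equation}\label{eq:virp}
 \mathcal P(\rho):=\rho+\rho g(\rho)-\int_0^\rho g .
\end{equation}
Let $R^\may$ and $R^\vir$ be the largest $R$ such that the respective expansion converges and is valid on $(0,R)$. Let $\rho^\may:=\sup\{\rho(z)\mid 0<z<R^\may\}$, and let $(0,\rho_\sat)$ be the largest interval of this form on which $f(\beta,\cdot)$ is analytic. Finally,
\[
 \nu^*:=\inf_{k\geq1}(E_k-ke_\infty),\qquad \nu_1:=-\inf_{k\geq2}\frac{E_k}{k-1}.
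\]
Under Assumption~\ref{ass:min}, either $0<\nu^*=-e_\infty=\nu_1$ or $0<\nu^*<-e_\infty<\nu_1$ \cite[Appendix A]{jansen}. The second case is the one with a polyatomic gas.

We use two known estimates. Recall that $k!\,b_k$ is the integral, with one point fixed, of the Ursell function $\varphi_k$.

\begin{theorem}[Mayer coefficients]\label{thm:known}
Let $v$ satisfy Assumption~\ref{ass:min}.
\begin{enumerate}
\item \cite[Theorem 3.1]{jansen} For fixed $k$, $b_k>0$ for large $\beta$, and $\beta^{-1}\log b_k\to-E_k$.
\item \cite[Proposition 1]{py} $|\varphi_k(u_1,\ldots,u_k)|$ is at most $e^{-\beta e_\infty k}$ times the number of trees on $\{1,\ldots,k\}$ all of whose edges satisfy $|u_i-u_j|\leq b$.
\end{enumerate}
\end{theorem}

By the second part and Cayley's formula, $|b_k|\leq(Ce^{-\beta e_\infty})^k$, and $|\Lambda|^{-1}\log\Xi_\Lambda(z)\to P(z)$ for $|z|\leq ce^{\beta e_\infty}$. Here $c,C>0$ do not depend on $\beta$. In the same disk, the probability that a bounded Borel set $A$ contains no particle,
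\[
 G_A(z):=\lim_{\Lambda\uparrow\R^d}\frac{\Xi_{\Lambda\setminus A}(z)}{\Xi_\Lambda(z)}
 =\exp\Bigl(-\sum_{k\geq1}\frac{z^k}{k!}\int\varphi_k\,\one(\exists i:\ u_i\in A)\Bigr),
\]
is analytic, with $|G_A|\leq e^{C|A|}$. These probabilities determine the Gibbs state.

Let $\hat R^\may$ be the supremum of all $R\leq R^\may$ such that every $G_A$ extends analytically to $|z|<R$, with $|G_A|\leq e^{\xi|A|}$ for some finite $\xi=\xi(\beta,R)$. Define $\hat R^\vir\leq R^\vir$ in the same way, using $\rho\mapsto G_A(\zeta(\rho))$. By inclusion-exclusion, the bound on $G_A$ holds whenever the correlation functions extend with Ruelle bounds $|\rho_n|\leq\xi^n$.

\section{Results and conjectures}\label{sec:results}

\begin{conjecture}[{Jansen \cite[Conjectures 3.4 and 3.9]{jansen}}]\label{conj}
For attractive potentials, as $\beta\to\infty$,
\begin{align}
 \beta^{-1}\log R^\may&\to e_\infty,\tag{M}\\
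 \beta^{-1}\log R^\vir&\to-\nu_1,\tag{V}\\
 \beta^{-1}\log\rho^\may&\to-\nu^*,\tag{D}\\
 \beta^{-1}\log\rho_\sat&\to-\nu^*\quad\text{provided }\rho_\sat\to0.\tag{S}
\end{align}
\end{conjecture}

Our main results concern potentials of the form
\begin{equation}\label{eq:kac}
 v(r)=v_0(r)-\alpha\gamma^dJ(\gamma r),\qquad \alpha,\gamma>0 .
\end{equation}
The range $1/\gamma$ is large, but it stays fixed in the thermodynamic and low-temperature limits.

\begin{assumption}[Reference potential and tail]\label{ass:kac}
\leavevmode
\begin{itemize}
\item For some $0<\hc\leq r_0$, $v_0$ is infinite on $[0,\hc)$, finite on $(\hc,\infty)$, continuous from $[\hc,\infty)$ to $\R\cup\{\infty\}$, and zero on $[r_0,\infty)$.
\item For some $a>0$ and every $N$, $v_0$ has an $N$-particle ground state inside a cube of volume $Na^d$.
\item $J$ is bounded, non-increasing, right-continuous, positive on $[0,1)$ and zero on $[1,\infty)$, with $\int_{\R^d}J(|u|)\dd u=1$.
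\end{itemize}
\end{assumption}

Let $U_0$ and $e^0_\infty$ be the energy and the ground state energy per particle for $v_0$. Let $\mathcal K\subset\R^2$ be the set of limit points of $\lambda^{-d}(|\omega|,U_0(\omega))$, where $\omega\subset[0,\lambda]^d$ and $\lambda\to\infty$. Set
\begin{equation}\label{eq:mustar}
 \mu_*:=\inf\Bigl\{\frac e\rho-\frac\alpha2\rho\ \Big|\ (\rho,e)\in\mathcal K,\ \rho>0\Bigr\}.
\end{equation}
We call $\alpha$ \emph{regular} if there are a minimizer $(\rho_1,e_1)$ and a constant $c>0$ such that
\begin{equation}\label{eq:regular}
 e-\tfrac\alpha2\rho^2-\mu_*\rho\geq c\rho(\rho-\rho_1)^2\quad\text{for all }(\rho,e)\in\mathcal K .
\end{equation}
In Appendix~\ref{app} we show that almost every $\alpha>0$ is regular. If $v_0$ is a pure hard core, every $\alpha>0$ is regular and $\rho_1$ is the close-packing density.

\begin{theorem}[Condensation]\label{thm:cond}
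Let $d\geq2$, suppose Assumption~\ref{ass:kac}, and let $\alpha$ be regular and $0<\eps\leq\rho_1/3$. There are $\gamma_0,\beta_0>0$ such that for every fixed $\gamma\leq\gamma_0$ the potential~\eqref{eq:kac} has the following properties.
\begin{enumerate}
\item For every $\beta\geq\beta_0$ there is a chemical potential $\mu_c(\beta)$ at which the left and right derivatives $\rho_\mp(\beta)$ of $p(\beta,\cdot)$ satisfy
\[
 \rho_-(\beta)\leq\eps,\qquad|\rho_+(\beta)-\rho_1|\leq\eps .
\]
\item As $\beta\to\infty$, $\mu_c(\beta)\to e_\infty$ and $\limsup\beta^{-1}\log\rho_-(\beta)\leq-\nu^*$.
\end{enumerate}
\end{theorem}

In particular, hard spheres with an attractive square well have a first-order phase transition at low temperature, as soon as the well is wide enough compared with the core. The theorem does not say whether the dense phase is liquid or solid.

\begin{theorem}[The conjectures for wide tails]\label{thm:conj}
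In the setting of Theorem~\ref{thm:cond}, let $J$ be continuous and $\gamma$ sufficiently small. Then $v$ satisfies Assumption~\ref{ass:min}, $\rho_\sat\to0$, and {\rm(M), (V), (D), (S)} all hold. Moreover $\beta^{-1}\log\rho_-\to-\nu^*$.
\end{theorem}

\begin{remark}[A dense class]
Conjecture (M) is posed in~\cite{jansen} for potentials that satisfy Assumption~\ref{ass:min} and have ground states with bounded volume per particle and interparticle distances bounded below. Every such potential is an admissible $v_0$, after inserting an arbitrarily small hard core if it has none. The tail in Eq.~\eqref{eq:kac} has integral $\alpha$ and supremum $\alpha\gamma^dJ(0)$, and both can be arbitrarily small. In this sense the four conjectures hold for a dense set of potentials.
\end{remark}

In dimension one there is no phase transition, so (S) is void.

\begin{theorem}[Dimension one]\label{thm:oned}
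Let $d=1$ and let $v$ satisfy Assumption~\ref{ass:min}.
\begin{enumerate}
\item {\rm(M)} and {\rm(V)} hold.
\item If $b\leq2\hc$, then $\liminf_{\beta\to\infty}\rho^\may\geq1/(2b)$. Thus {\rm(D)} is false.
\end{enumerate}
\end{theorem}

The last result needs no restriction on the dimension or on the shape of the potential.

\begin{theorem}[General potentials]\label{thm:general}
Let $d\geq1$ and let $v$ satisfy Assumption~\ref{ass:min}.
\begin{enumerate}
\item If $\nu_1>-e_\infty$, then {\rm(V)} holds.
\item In all cases, $\beta^{-1}\log\hat R^\may\to e_\infty$ and $\beta^{-1}\log\hat R^\vir\to-\nu_1$.
\end{enumerate}
\end{theorem}

The first part is proven in~\cite[Theorem 3.8]{jansen} when $E_k/(k-1)$ has a unique minimizer. The second part says that (M) or (V) can only fail through a cancellation which lets the pressure series converge exponentially farther than the expansion of the state. We cannot rule this out for every potential in $d\geq2$. For instance, we do not prove Conjecture~\ref{conj} for the soft disk potential discussed in~\cite{jansen}, without an added tail.

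\section{Radii of convergence for general potentials}\label{sec:general}

This section contains the proof of Theorem~\ref{thm:general}. The two lemmas follow~\cite{jansen} and~\cite{penrose}; we include proofs because we only suppose Assumption~\ref{ass:min}.

For $\mu<e_\infty$ let $\nu(\mu):=\inf_k(E_k-k\mu)$. This function is concave, hence continuous, and tends to $\nu^*$ as $\mu\uparrow e_\infty$. Given $\mu<e_\infty$ and $A>0$, Theorem~\ref{thm:known} provides $K$ such that $\sum_{k>K}k^2|b_k|e^{\beta\mu k}\leq e^{-A\beta}$ for large $\beta$. It also describes the first $K$ terms. Therefore
\begin{equation}\label{eq:nu}
 \rho(e^{\beta\mu})=e^{-\beta\nu(\mu)+o(\beta)},\qquad\sum_kk|b_k|e^{\beta\mu k}=e^{-\beta\nu(\mu)+o(\beta)} .
\end{equation}

\begin{lemma}[Lower bounds]\label{lem:lower}
The lower limits of $\beta^{-1}\log$ of $\hat R^\may$, $\hat R^\vir$, $\rho^\may$ and $\rho_\sat$ are at least $e_\infty$, $-\nu_1$, $-\nu^*$ and $-\nu^*$, respectively.
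\end{lemma}

\begin{proof}
We have seen that $\hat R^\may\geq ce^{\beta e_\infty}$. Fix $\mu<e_\infty$. For large $\beta$ the first $K$ coefficients are positive, so $\rho'(z)\geq1/2$ on $[0,e^{\beta\mu}]$. Hence both $\rho^\may$ and $\rho_\sat$ are at least $\rho(e^{\beta\mu})$. Now use Eq.~\eqref{eq:nu} and let $\mu\uparrow e_\infty$.

If $\mu<-\nu_1$, then $(k-1)\mu<E_k$ for all $k\geq2$. Thus for large $\beta$ we have $|\rho'(z)-1|\leq1/2$ on the disk $|z|\leq e^{\beta\mu}$. So $\rho(z)$ is injective there and its image contains the disk of radius $e^{\beta\mu}/2$. This gives $\hat R^\vir\geq e^{\beta\mu}/2$.
\end{proof}

\begin{lemma}[Upper bound from an a priori estimate]\label{lem:cara}
Suppose that $P$ is analytic in $|z|<R_\beta$ and satisfies $\Re P(z)\leq|z|e^{-\beta e_\infty}$ there. Then $\limsup\beta^{-1}\log R_\beta\leq e_\infty$.
\end{lemma}

\begin{proof}
Carath\'eodory's inequality gives $|b_k|r^k\leq2re^{-\beta e_\infty}$ for $r<R_\beta$. By Theorem~\ref{thm:known} the upper limit is at most $(E_k-e_\infty)/(k-1)$. Let $k\to\infty$.
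\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:lower}, only upper bounds are needed.

1. Let $-\nu_1<\mu<e_\infty$ and $r=e^{\beta\mu}$. If $R^\vir>\sum_kk|b_k|r^k$, then the identity $\zeta(\rho(z))=z$ extends to $|z|<r$, so $\rho(z)$ is injective in this disk. Littlewood's coefficient bound for univalent functions~\cite[Chapter 2]{duren} gives $k|b_k|r^{k-1}\leq ek$ for all $k$. This fails for large $\beta$, because $(k-1)\mu>E_k$ for some $k$. By Eq.~\eqref{eq:nu}, $\limsup\beta^{-1}\log R^\vir\leq-\nu(\mu)$. Let $\mu\downarrow-\nu_1$ and note that $\nu(-\nu_1)=\nu_1$.

2. Fix $\beta$. The functions $\psi_\Lambda:=|\Lambda|^{-1}\log|\Xi_\Lambda|$ are subharmonic, vanish at $0$, and are bounded above by Eq.~\eqref{eq:stab}. Along some sequence of growing cubes they converge in $L^1_\mathrm{loc}(\mathbb C)$ to a subharmonic function $\psi$ \cite[Theorem 4.1.9]{hormander}. We have $\psi(z)\leq|z|e^{-\beta e_\infty}$, and $\psi=\Re P$ near $0$.

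Let $A$ be the shell of points outside $\Lambda$ within distance $b$ of $\Lambda$. An empty shell decouples $\Lambda$ from the outside, so near $0$
\begin{equation}\label{eq:shell}
 G_A=\Xi_\Lambda\,G_{A\cup\Lambda}.
\end{equation}
Let $R<\hat R^\may$. Then Eq.~\eqref{eq:shell} extends to $|z|<R$, and every zero of $\Xi_\Lambda$ in this disk is a zero of $G_A$. Since $G_A(0)=1$, Jensen's formula bounds the number of these zeros in any smaller disk by $O(|A|)=o(|\Lambda|)$. Hence $\Delta\psi=0$ in $|z|<R$. So $\psi=\Re P$ in this disk, and Lemma~\ref{lem:cara} gives the bound on $\hat R^\may$.

Now let $R<\hat R^\vir$ and $\Omega:=\zeta(\{|\rho|<R\})$. Since $\zeta$ is an open map, each compact subset of $\Omega$ lies in the image of a smaller disk. The same count, applied to Eq.~\eqref{eq:shell} composed with $\zeta$, shows that $\psi$ is harmonic in $\Omega$. Thus $2z\partial_z\psi$ is holomorphic in $\Omega$. It equals $\rho(z)$ near $0$, so it is a left inverse of $\zeta$, and $\zeta$ is injective. By Koebe's theorem $\Omega$ contains the disk $|z|<R/4$. Lemma~\ref{lem:cara} gives $\limsup\beta^{-1}\log\hat R^\vir\leq e_\infty$. This is the claim if $\nu_1=-e_\infty$; otherwise use part~1.
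\end{proof}

\section{The one-dimensional gas}\label{sec:oned}

In dimension one, an analytic continuation of the pressure remains the logarithm of an eigenvalue. This gives the a priori bounds needed for Theorem~\ref{thm:oned}. Write $B=-e_\infty>0$ and $w=ze^{\beta B}$. Constants in this section do not depend on $\beta$.

\begin{lemma}[Transfer operator]\label{lem:transfer}
There is an entire family $T_w$ of Hilbert-Schmidt operators with the following properties.
\begin{enumerate}
\item All eigenvalues have modulus at most $e^{b|w|}$.
\item There are $w_0,C>0$ with $Cw_0<1/4$ such that for $|w|\leq w_0$ one eigenvalue is $e^{bP(z)}$, with $|e^{bP(z)}-1|\leq C|w|$ and $|P'(z)|\leq Ce^{\beta B}$, and all others have modulus at most $C|w|$.
\item $e^{bP(z)}$ is an eigenvalue of $T_w$ throughout the disk of convergence of $P$. Likewise, $e^{b\mathcal P(\rho)}$ is an eigenvalue for $z=\zeta(\rho)$ throughout the disk of convergence of $g$.
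\end{enumerate}
\end{lemma}

\begin{proof}
Consider the configurations of finite energy in $[0,b)$, with the measure $\dd\omega=\sum_k\dd u_1\cdots\dd u_k/k!$. Its mass is at most $e^b$. Put $\tilde U(\omega):=U(\omega)+B|\omega|\geq0$. We normalize the kernel with a sub-action, as in Aubry-Mather theory:
\[
 W(\omega):=\inf\{\tilde U(\omega''\cup\omega)\mid\omega''\subset(-\infty,0)\text{ finite}\}.
\]
This function is universally measurable, and $W(\emptyset)=0$. Let $D(\omega,\omega'):=\tilde U(\omega\cup(\omega'+b))-\tilde U(\omega)$. Since $\omega''$ does not interact with $\omega'+b$, we have $W(\omega')\leq W(\omega)+D(\omega,\omega')$. Therefore
\[
 K(\omega,\omega'):=\exp\bigl(-\beta[W(\omega)+D(\omega,\omega')-W(\omega')]\bigr)\leq1 .
\]
Let $T_w$ be the operator on $L^2(\dd\omega)$ with kernel $K(\omega,\omega')w^{|\omega'|}$. The terms $W$ telescope, so $\Xi_{[0,nb)}(z)=(T_w^{n+1}\one_{\{\emptyset\}})(\emptyset)$.

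Eigenfunctions for non-zero eigenvalues are bounded, and $\int|w|^{|\omega'|}\dd\omega'\leq e^{b|w|}$. This gives~1.

The operator $T_0$ is a rank one projection of norm at most $e^{b/2}$, and $\|T_w-T_0\|\leq C|w|$ for $|w|\leq1$. By analytic perturbation theory, for $|w|$ below a constant the spectrum consists of a simple eigenvalue $1+O(|w|)$ and a part of size $O(|w|)$. The formula for $\Xi_{[0,nb)}$ identifies the simple eigenvalue as $e^{bP(z)}$. Cauchy's estimate bounds $P'$. This gives~2.

The regularized determinant $\det_2(1-e^{-bt}T_w)$ is entire in $(t,w)$ and vanishes exactly when $e^{bt}$ is an eigenvalue~\cite[Chapter 9]{simon}. So~3 follows from~2 and the identity theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oned}, part 1]
By Lemma~\ref{lem:transfer}, $\Re P(z)\leq|z|e^{\beta B}$ on the whole disk of convergence. By Lemma~\ref{lem:cara} its radius is at most $e^{\beta e_\infty+o(\beta)}$. With Lemma~\ref{lem:lower}, this proves (M).

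For (V), by Theorem~\ref{thm:general} and Lemma~\ref{lem:lower} it suffices to show $R^\vir\leq e^{\beta e_\infty+o(\beta)}$. Let $\beta$ be large and put
\[
 R:=\min(R^\vir/2,\ 2^{-15}/b),\qquad t_0:=3\beta B,\qquad m(s):=\max_{|\rho|\leq s}|g(\rho)| .
\]
Suppose that $|\rho|\leq R$ and $g(\rho)=-t$ with real $t\geq t_0$. The corresponding $w=\zeta(\rho)e^{\beta B}$ satisfies $|w|\leq Re^{-2t/3}$.

Assume first that $e^{b\mathcal P(\rho)}$ is the eigenvalue close to $1$. By continuity the same holds nearby, so $\mathcal P-P\circ\zeta$ is locally constant. Since $\mathcal P'=\rho\zeta'/\zeta$, we get $e^t=\rho/\zeta=P'(\zeta)$. This contradicts $|P'|\leq Ce^{\beta B}$.

Therefore $|e^{b\mathcal P(\rho)}|\leq C|w|\leq e^{-t/2}$. By Eq.~\eqref{eq:virp},
\[
 t\leq2b|\mathcal P(\rho)|\leq2bR\bigl(1+2m(|\rho|)\bigr)<t_0+2^{-13}m(|\rho|).
\]
We have shown that on each disk $|\rho|\leq s\leq R$, the function $g+t_0+2^{-13}m(s)$ omits the half-line $(-\infty,0]$.

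Let $\hat\rho$ maximize $(R-|\rho|)^{10}|g(\rho)|$ on $|\rho|\leq R$. Put $\delta=R-|\hat\rho|$ and $\hat m=|g(\hat\rho)|$. Radial differentiation gives $|g'(\hat\rho)|\geq10\hat m/\delta$, and maximality gives $m(R-\delta/2)\leq2^{10}\hat m$. Hence $h:=(g+t_0+\hat m/8)^{1/2}$ has positive real part in the disk $|\rho-\hat\rho|<\delta/2$. The Schwarz lemma gives $|h'(\hat\rho)|\leq4|h(\hat\rho)|/\delta$, that is,
\[
 |g'(\hat\rho)|\leq8(\hat m+t_0+\hat m/8)/\delta .
\]
Comparing the two bounds on $|g'(\hat\rho)|$ yields $\hat m\leq8t_0$. Consequently $|g|\leq2^{13}t_0$ for $|\rho|\leq R/2$.

Since $g(0)=0$, it follows that $|g|\leq1/2$ for $|\rho|\leq r:=R/(2^{15}t_0)$. By Rouch\'e's theorem $\zeta$ has an analytic inverse on $|z|<r/2$, so the Mayer series converges there. Hence $R\leq e^{\beta e_\infty+o(\beta)}$, and $R=R^\vir/2$ for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oned}, part 2]
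Only nearest neighbors interact. Therefore $P=\beta p$ is the unique positive solution of Takahashi's equation~\cite{takahashi}
\[
 \frac1z=Q(P):=\frac{e^{-bP}}P+\int_0^be^{-\beta v(r)-Pr}\dd r .
\]
Put $A:=\int_0^be^{-\beta v(r)}\dd r$, $\bar a:=A^{-1}\int_0^bre^{-\beta v(r)}\dd r$ and $s:=(\bar aA)^{-1/2}$. Then $A\to\infty$ and $\hc\leq\bar a\leq b$. For complex $0<|P|\leq s$,
\[
 Q(P)=A+\frac1s\Bigl(\frac sP-\frac Ps\Bigr)+O(1).
\]
On $|P|=s$ the middle term is imaginary and of order $\sqrt A$, so $|Q|\leq A+C$ there. For $|z|<1/(A+C)$, Rouch\'e's theorem shows that $P-zPQ(P)$ has exactly one zero in $|P|<s$. It is analytic in $z$. For positive $z$ it is the physical solution, because $Q(s)<1/z$. Thus $R^\may\geq1/(A+C)$.

Fix $\theta\in(0,1)$. For large $\beta$ we have $Q(\theta s)>A+C$, so $P=\theta s$ corresponds to an activity below $R^\may$. The density there is
\[
 -\frac{Q(\theta s)}{Q'(\theta s)}=\frac{1+o(1)}{\bar a(1+\theta^{-2})}.
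\]
Use $\bar a\leq b$ and let $\theta\uparrow1$.
\end{proof}

\section{Coarse-graining and patching}\label{sec:coarse}

From now on we are in the setting of Theorem~\ref{thm:cond}. In this section and the next, $c$ and $C$ depend only on $d,v_0,J,\alpha$, and $o(1)$ refers to $\gamma\to0$, uniformly in all other variables.

Let $L:=(4\sqrt d\,\gamma)^{-1}$, $V:=L^d$ and $J_\gamma(u):=\gamma^dJ(\gamma|u|)$. We work on a torus of side $ML$, with $M$ large. Divide it into \emph{blocks} $Q_x$ of side $L$, indexed by $\T:=(\Z/M\Z)^d$. We give $\T$ the maximum distance $\|\cdot\|$, and call sites at distance $1$ adjacent. Blocks at distance more than $r:=\lceil4\sqrt d\rceil$ do not interact. For $u,u'$ in equal or adjacent blocks, $J_\gamma(u-u')\geq c/V$.

We only consider configurations $\omega$ of finite energy, and write $\omega_x:=\omega\cap Q_x$. Because of the hard core, $|\omega_x|\leq CV$, and each particle has interaction energy at least $-C$ with any set of other particles.

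Divide each block into $\lceil\sqrt L\rceil^d$ equal cubic \emph{cells}, of side $\lambda$. Let $\varrho(u)\leq C$ be the number of particles in the cell containing $u$, divided by $\lambda^d$. With $\rho_0:=0$, define for $s\in\{0,1\}$
\[
 m^s_x:=\frac1V\int_{Q_x}(\varrho-\rho_s)^2,\qquad\delta_x:=\min_s\sum_{\|y-x\|\leq1}m^s_y .
\]
Both are bounded by $C$. They measure the distance from the two mean-field phases. The local energy $h_x$ is defined by
\[
 Vh_x:=\frac12\sum_{u\in\omega_x}\sum_{u'\in\omega\setminus\{u\}}v(|u-u'|)-\mu|\omega_x|
 +\frac\alpha4\int_{Q_x}\!\int J_\gamma(u-u')\bigl(\varrho(u')^2-\varrho(u)^2\bigr)\dd u'\dd u .
\]
The last term sums to zero over $x$, so $V\sum_xh_x=U-\mu|\omega|$. Moreover $h_x$ depends only on the blocks within distance $r$ of $x$.

Since $J$ is Riemann integrable and $\gamma\lambda\to0$, we may replace the double sum of $J_\gamma$ by its integral against $\varrho(u)\varrho(u')$, with error $o(V)$. Let $U^0_x$ be the contribution of $v_0$ to the first term. Then
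\begin{equation}\label{eq:h}
 Vh_x=U_x^0-\mu|\omega_x|-\frac\alpha2\int_{Q_x}\varrho^2+\frac\alpha4\int_{Q_x}\!\int J_\gamma(u-u')\bigl(\varrho(u)-\varrho(u')\bigr)^2\dd u'\dd u+o(V).
\end{equation}

Next we define the patching. Take configurations $\omega^1,\omega^2,\ldots$ and a map $i:\T\to\N$. Let $\Sigma_k$ be the set of $x$ such that $i(y)\neq i(x)$ for some $\|y-x\|\leq k$. The \emph{patch} $\tilde\omega$ is obtained by placing $\omega_x^{i(x)}$ in each block $Q_x$ and then, for $x\in\Sigma_1$, deleting the particles of $Q_x$ within distance $r_0$ of $\partial Q_x$. Put $\bar r:=2r+1$.

\begin{lemma}[Cost of defects and of seams]\label{lem:energy}
There are $c_1,C_1>0$, depending only on $d,v_0,J,\alpha$, such that for all $\mu\leq0$ and $s\in\{0,1\}$,
\begin{gather}
 h_x\geq c_1\delta_x-C(\mu-\mu_*)_+-o(1),\label{eq:defect}\\
 \sum_xh_x(\tilde\omega)\leq\sum_xh_x(\omega^{i(x)})+\sum_{x\in\Sigma_{\bar r}}\bigl(C_1m_x^s(\omega^{i(x)})+o(1)\bigr).\label{eq:seam}
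\end{gather}
\end{lemma}

\begin{proof}
For $\rho\geq0$ we have $\rho(\rho-\rho_1)^2\geq\frac12\rho_1\min_s(\rho-\rho_s)^2$. By Eq.~\eqref{eq:regular}, a configuration $\omega'$ in a single cell, with density $\varrho$, satisfies
\[
 \lambda^{-d}U_0(\omega')-\tfrac\alpha2\varrho^2-\mu_*\varrho\geq c\min_s(\varrho-\rho_s)^2-o(1).
\]
Indeed, a violating sequence with $\lambda\to\infty$ would have a limit point in $\mathcal K$. Pairs in different cells contribute at least $-CV/\lambda$ to $U^0_x$. Let $Q_x^+$ be the union of $Q_x$ and its adjacent blocks. Eq.~\eqref{eq:h} gives
\[
 h_x\geq\frac cV\int_{Q_x}\Bigl[\min_s(\varrho(u)-\rho_s)^2+\frac1V\int_{Q_x^+}(\varrho(u)-\varrho(u'))^2\dd u'\Bigr]\dd u-C(\mu-\mu_*)_+-o(1).
\]
For every $u$ the bracket is at least $\delta_x/(2\cdot3^d)$. This proves Eq.~\eqref{eq:defect}.

If $x\notin\Sigma_{r+1}$, then $h_x(\tilde\omega)=h_x(\omega^{i(x)})$. For $x\in\Sigma_{r+1}$ we compare the terms of Eq.~\eqref{eq:h}. Two particles of $\tilde\omega$ at distance less than $r_0$ come from the same configuration. So $\tilde\omega$ has finite energy, and $U^0_x(\tilde\omega)$ is a subsum of $U_x^0(\omega^{i(x)})$. The missing non-zero terms involve a particle within distance $2r_0$ of $\partial Q_x$. There are $O(L^{d-1})$ of them, and $v_0$ is bounded below. Thus the first term increases by at most $o(V)$.

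The second term does not increase, as $\mu\leq0$. Deletion only affects cells that touch the boundary of a block. Hence the third term changes by $o(V)$, and $m_y^s(\tilde\omega)=m^s_y(\omega^{i(y)})+o(1)$.

The fourth term is non-negative for $\omega^{i(x)}$. For $\tilde\omega$ it is at most $\alpha V\sum_{\|y-x\|\leq r}m^s_y(\tilde\omega)$, and these sites $y$ belong to $\Sigma_{\bar r}$. Summing over $x$ gives Eq.~\eqref{eq:seam}.
\end{proof}

We now fix a threshold $\kappa$. By Lemma~\ref{lem:regular}, $c_*:=(e^0_\infty-\mu_*)/3$ is positive, and $\mu_*+c_*<0$. Call a block \emph{crowded} if $|\omega_x|>\sqrt\kappa\,V$. In a configuration without crowded blocks, the tail energy is at least $-C\sqrt\kappa\,|\omega|$. The bound $U_0(\omega)\geq e^0_\infty|\omega|$ also holds on the torus, as one sees by periodic repetition. So we can fix $0<\kappa\leq\eps^2/4$ such that
\begin{equation}\label{eq:dilute}
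 U(\omega)-\mu|\omega|\geq c_*|\omega|\quad\text{if }\mu\leq\mu_*+c_*\text{ and no block is crowded.}
\end{equation}

Let $\sigma_x$ be the $s$ that minimizes $m_x^s$, with $\sigma_x=0$ in case of a tie. Then $m_x^{\sigma_x}\leq\delta_x$. Call $x$ \emph{bad} if $\delta_x\geq\kappa$. Since $m^0_y+m^1_y\geq\rho_1^2/2>2\kappa$, a site $x$ that is not bad satisfies
\begin{equation}\label{eq:good}
 \sigma_y=\sigma_x\ \text{ for }\|y-x\|\leq1,\qquad\bigl||\omega_x|/V-\rho_{\sigma_x}\bigr|\leq\sqrt\kappa .
\end{equation}

\section{Interfaces and their entropy}\label{sec:entropy}

Let $\P$ be the grand-canonical Gibbs measure on the torus. We consider random pairs $Y=(I,\tau)$, where $I$ is a set of bad sites and $\tau\in\{0,1\}^\T$. We require $Y$ to be a function of $\omega$ that commutes with the translations of $\T$. One should think of $I$ as the long interfaces, and of $\tau$ as $\sigma$ with the short interfaces erased. Let $N_j$ be the set of sites within distance $j$ of $I$, and let $H(Y)$ be the Shannon entropy of $Y$.

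\begin{prop}[Entropy bound]\label{prop:key}
There are $\ell\in\N$ and $\eta,c_2>0$, depending only on $d,v_0,J,\alpha,\kappa$, with the following property. Suppose that $\beta\geq1/\eta$, $\mu\leq0$, the error terms in Eqs.~\eqref{eq:defect} and~\eqref{eq:seam} are at most $\eta$, and
\begin{enumerate}
\item[(a)] adjacent sites $x,y$ with $\tau_x\neq\tau_y$ both belong to $I$;
\item[(b)] $\tau=\sigma$ on $N_\ell$;
\item[(c)] $\P(\tau_0\neq\sigma_0)\leq\eta\,\P(\tau_0=s,\ 0\notin N_\ell)$ for $s=0,1$.
\end{enumerate}
Then $c_2\beta V\,\E|I|\leq H(Y)$.
\end{prop}

\begin{proof}
\emph{1. Where to cut.} Let $\pi:=\P(0\in I)$, which we may assume positive, and $a_j:=\E[\delta_0\one(0\in N_j)]$. Then
\[
 \kappa\pi\leq a_0\leq a_1\leq\cdots\leq a_\ell\leq C(2\ell+1)^d\pi .
\]
Let $\eps_1>0$ be a constant to be chosen in step~4. Take $\ell=n_0\bar r$ with $n_0$ so large that $(1+\eps_1)^{n_0}\kappa>C(2\ell+1)^d$. Then there is a deterministic $j\leq\ell-\bar r$ with
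\[
 a_{j+\bar r}-a_j\leq\eps_1a_j .
\]
Put $D_s:=\{x\notin N_j\mid\tau_x=s\}$ and $\theta_s:=\P(0\in D_s)$. The sets $D_0,D_1,N_j$ partition $\T$. By (a) and (b),
\begin{equation}\label{eq:geom}
 x\in D_s,\ \ y\notin D_s,\ \ \|x-y\|\leq\bar r\quad\Longrightarrow\quad x\in N_{j+\bar r}\setminus N_j\ \text{ and }\ m_x^s\leq\delta_x .
\end{equation}
Indeed, either $y\in N_j$, or $\tau_y\neq\tau_x$ and a shortest path from $x$ to $y$ meets $I$. In both cases $x\in N_{j+\bar r}\subset N_\ell$, so $\sigma_x=\tau_x=s$.

\emph{2. Local free energy.} Let $S(\mathbb Q)\geq0$ denote relative entropy with respect to the Poisson process of unit intensity. The Gibbs variational principle says that $\P$ minimizes
\[
 \frac1{|\T|}\Bigl(\frac{S(\mathbb Q)}{\beta V}+\int\sum_xh_x\,\dd\mathbb Q\Bigr)
\]
among all probability measures $\mathbb Q$. Call the minimum $F$. Testing with the empty configuration gives $F\leq1/\beta\leq\eta$.

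Let $\P^Y$ be the conditional law given $Y$. Then $\E\,S(\P^Y)=S(\P)+H(Y)$. Order the blocks in some fixed way. Let $S_x(Y)\geq0$ be the mean relative entropy, under $\P^Y$, of the conditional law of $\omega_x$ given the earlier blocks. The chain rule gives $S(\P^Y)=\sum_xS_x(Y)$. By convexity, conditioning on fewer blocks lowers the mean relative entropy. Hence for every $A\subset\T$, the marginal of $\P^Y$ on the blocks of $A$ satisfies
\begin{equation}\label{eq:shearer}
 S(\P^Y_A)\leq\sum_{x\in A}S_x(Y).
\end{equation}
Define $\phi_x:=h_x+S_x(Y)/(\beta V)$ and $\Phi_s:=|\T|^{-1}\sum_x\E[\phi_x\one(x\in D_s)]$. On $N_j$ we use $\phi_x\geq c_1\delta_x-\eta$, and obtain
\begin{equation}\label{eq:upper}
 \Phi_0+\Phi_1\leq F+\frac{H(Y)}{\beta V|\T|}-c_1a_j+\eta\,\P(0\in N_j).
\end{equation}

\emph{3. Filling the torus with one phase.} We claim that for $s=0,1$,
\begin{equation}\label{eq:claim}
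 \theta_sF\leq\Phi_s+C_2(a_{j+\bar r}-a_j)+C_2\eta\,\P(0\in N_\ell),
\end{equation}
where $C_2$ depends only on $d,v_0,J,\alpha$.

If $\E[h_0\one(0\in D_s)]\geq\eta\theta_s$, then $\Phi_s\geq\eta\theta_s\geq\theta_sF$ and we are done. Otherwise $\theta_s>0$, and Eq.~\eqref{eq:defect} gives $\E[\delta_0\mid0\in D_s]\leq2\eta/c_1$. On the event $0\in D_s$ we have $m^s_0\leq\delta_0+C\one(\sigma_0\neq\tau_0)$. With (c) this yields
\begin{equation}\label{eq:pure}
 \E[m_0^s\mid0\in D_s]\leq C\eta .
\end{equation}

Let $\omega^1,\omega^2,\ldots$ be independent samples of $\P$, and let $i(x)$ be the first $k$ with $x\in D_s(\omega^k)$. It is almost surely finite. The sample $\omega^{i(x)}$ has law $\P(\,\cdot\mid x\in D_s)$. It is independent of $i(x)$ and of the samples before it.

Condition on all the $Y^k:=Y(\omega^k)$. Then the map $i$ is fixed, and the $\omega^k$ are independent with laws $\P^{Y^k}$. Before deletion, the law of the patch is a product of marginals of these laws. By Eq.~\eqref{eq:shearer} its relative entropy is at most $\sum_xS_x(Y^{i(x)})$. Emptying a fixed region raises relative entropy by at most the volume of the region, here by at most $V|\Sigma_1|$.

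We insert the conditional law of $\tilde\omega$ into the variational principle, apply Eq.~\eqref{eq:seam}, and average over the $Y^k$. The result is
\begin{equation}\label{eq:test}
 F\leq\frac{\Phi_s}{\theta_s}+\frac1{|\T|}\sum_x\sum_{\|y-x\|\leq\bar r}\E\Bigl[\bigl(C_1m_x^s(\omega^{i(x)})+2\eta\bigr)\one\bigl(i(y)\neq i(x)\bigr)\Bigr].
\end{equation}
We split each expectation according to the order of $i(x)$ and $i(y)$.

If $i(y)>i(x)$, then $y\notin D_s(\omega^{i(x)})$. By Eq.~\eqref{eq:geom} this part is at most
\[
 \theta_s^{-1}\bigl[C_1(a_{j+\bar r}-a_j)+2\eta\,\P(0\in N_\ell)\bigr].
\]
The event $i(y)<i(x)$ is determined by the samples before $\omega^{i(x)}$, so it is independent of $\omega^{i(x)}$. It implies $x\notin D_s(\omega^{i(y)})$. By Eq.~\eqref{eq:geom}, with $x$ and $y$ exchanged, its probability is at most $\P(0\in N_\ell)/\theta_s$. By Eq.~\eqref{eq:pure} this part is at most $C\eta\,\P(0\in N_\ell)/\theta_s$.

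Multiplying Eq.~\eqref{eq:test} by $\theta_s$ proves the claim.

\emph{4. Conclusion.} Sum Eq.~\eqref{eq:claim} over $s$ and insert Eq.~\eqref{eq:upper}. Since $\theta_0+\theta_1=1-\P(0\in N_j)$ and $F\leq\eta$, we find
\[
 (c_1-2C_2\eps_1)a_j\leq\frac{H(Y)}{\beta V|\T|}+(2C_2+2)\,\eta\,(2\ell+1)^d\pi .
\]
Choose $\eps_1=c_1/(4C_2)$, which fixes $\ell$. The left side is then at least $c_1\kappa\pi/2$. Next choose $\eta$ so small that the last term is at most $c_1\kappa\pi/4$. The proposition follows with $c_2=c_1\kappa/4$.
\end{proof}

\section{The density jump and the saturated gas}\label{sec:jump}

It remains to prove Theorems~\ref{thm:cond} and~\ref{thm:conj}. Fix $\ell,\eta,c_2$ from Proposition~\ref{prop:key}; constants may now depend on them. Fix $\mu^+\in(\mu_*,\mu_*+c_*]$ so that the term $C(\mu^+-\mu_*)$ in Eq.~\eqref{eq:defect} is at most $\eta/2$. For small $\gamma$, the hypothesis on the error terms then holds for all $\mu\leq\mu^+$. Let $\beta\geq1/\eta$ and
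\[
 q:=\exp(-c_2\beta V/4).
\]
By decreasing $\gamma_0$ we can make $q$ as small as we wish, uniformly in $\beta$.

Join two bad sites if their distance is at most $\ell$, and call the connected components \emph{contours}. Let $I_n$ be the union of the contours of diameter at least $n$, and $\pi_n:=\P(0\in I_n)$. The dimension matters in the following lemma.

\begin{lemma}[Erasing short contours]\label{lem:erase}
Let $d\geq2$ and $0\leq n<M/4$. There is a labeling $\tau^n$, covariant under translations, such that $(I_n,\tau^n)$ satisfies {\rm(a)} and {\rm(b)}, and
\begin{equation}\label{eq:flip}
 \P(\tau_0^n\neq\sigma_0)\leq\sum_{k<n}(2k+1)^d\pi_k .
\end{equation}
If {\rm(c)} holds as well, then
\begin{equation}\label{eq:pin}
 \pi_n\leq q^{1+n/\ell}+M^{-d}.
\end{equation}
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:good}, adjacent sites with different values of $\sigma$ are both bad, and so belong to the same contour. Let $\mathcal E_\Gamma$ be the set of such pairs in the contour $\Gamma$. Every triangle of mutually adjacent sites contains $0$ or $2$ pairs from $\mathcal E_\Gamma$.

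If $\Gamma$ has diameter less than $n$, regard it as a subset of $\Z^d$. Triangles generate all cycles of the adjacency graph of $\Z^d$. Hence there is a $\{0,1\}$-valued function $\chi_\Gamma$ that changes value exactly across the pairs of $\mathcal E_\Gamma$. Since $d\geq2$, the complement of the smallest box containing $\Gamma$ is connected. So there is a unique such $\chi_\Gamma$ that vanishes outside this box, and we regard it as a function on $\T$. Put
\[
 \tau^n:=\sigma+\sum_{\operatorname{diam}\Gamma<n}\chi_\Gamma\pmod 2 .
\]
Then (a) holds by construction. If $\chi_\Gamma(0)=1$ and $\Gamma$ has diameter $k$, then $0$ is within distance $k$ of $I_k$. This gives Eq.~\eqref{eq:flip}.

Let $\Gamma'$ be a contour of diameter at least $n$, and $\Gamma$ one of smaller diameter than $n$. The $\ell$-neighborhood of $\Gamma'$ is connected and disjoint from $\Gamma$, so $\chi_\Gamma$ is constant on it. It does not fit into the box of $\Gamma$, so the constant is $0$. This proves (b).

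Now let $Y=(I_n,\tau^n)$. By (a), $\tau^n$ is determined by its values on $I_n$ and at one further site. Each contour in $I_n$ has at least $1+n/\ell$ sites. At most $C^k$ possible contours with $k$ sites contain a given site. For $t:=c_2\beta V/2$, Gibbs' inequality gives
\[
 H(Y)\leq t\,\E|I_n|+\log\sum_{(I,\tau)}e^{-t|I|}\leq t\,\E|I_n|+\log2+|\T|\sum_{k\geq1+n/\ell}(2Ce^{-t})^k ,
\]
where the first sum runs over the possible values of $Y$. Proposition~\ref{prop:key} says that $H(Y)\geq2t\,\E|I_n|$. For small $\gamma$ we have $t\geq2$ and $2Ce^{-t}\leq e^{-t/2}=q\leq1/2$, and Eq.~\eqref{eq:pin} follows.
\end{proof}

For $n=0$ we have $\tau^0=\sigma$, so (c) is automatic. Thus the probability $\pi_0$ that a site is bad is always at most $q+M^{-d}$.

\begin{prop}[Forbidden densities]\label{prop:gap}
Let $\gamma$ be small, and suppose that $p(\beta,\cdot)$ is differentiable at $\mu\leq\mu^+$. Then there is $s\in\{0,1\}$ such that $|\rho(\beta,\mu)-\rho_s|\leq\eps$ and, for all large $M$,
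\begin{equation}\label{eq:phase}
 \P(\sigma_0\neq s\text{ or }0\text{ is bad})\leq2\sqrt q .
\end{equation}
\end{prop}

\begin{proof}
Periodic boundary conditions change $\log\Xi$ only by a surface term. So the pressure on the torus converges to $p$ for every chemical potential. By the exponential Chebyshev inequality, the bounded variable $X:=|\omega|/(V|\T|)$ converges in probability to $\rho(\beta,\mu)$.

Suppose that for arbitrarily large $M$ both events $\sigma_0=0$ and $\sigma_0=1$ have probability at least $\sqrt q$. For such $M$ we prove Eq.~\eqref{eq:pin} for all $n\leq\lceil\sqrt M\rceil$, by induction. If it holds for all $k<n$, then Eq.~\eqref{eq:flip} gives
\[
 \P(\tau_0^n\neq\sigma_0)\leq Cq+CM^{(d+1)/2-d}\leq2Cq
\]
for large $M$. Moreover $\P(0\in N_\ell)\leq(2\ell+1)^d\pi_0$. Hence $\P(\tau^n_0=s,\ 0\notin N_\ell)\geq\sqrt q-C'q$. Since $q$ is small, (c) holds, and Lemma~\ref{lem:erase} completes the induction step.

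Take $n=\lceil\sqrt M\rceil$. Any two sites are joined by a path of at most $M$ sites. By (a), $\P(\tau^n_0\neq\tau^n_x)\leq M\pi_n$, and this tends to $0$. Therefore $\P(\sigma_0\neq\sigma_x)\leq Cq$ for all $x\in\T$. With Eq.~\eqref{eq:good} and the bound on $\pi_0$ we obtain
\[
 \bigl|\E[X\mid\sigma_0=s]-\rho_s\bigr|\leq\sqrt\kappa+C\sqrt q\leq\eps,\qquad s=0,1 .
\]
Both conditional expectations converge to $\rho(\beta,\mu)$, because the conditioning events have probability at least $\sqrt q$. This contradicts $\eps\leq\rho_1/3$.

So for each large $M$ there is an $s$ with $\P(\sigma_0\neq s)<\sqrt q$. Then Eq.~\eqref{eq:phase} holds, and $|\E X-\rho_s|\leq\eps$ by Eq.~\eqref{eq:good}. Since $\E X$ converges, $s$ is eventually independent of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}, part 1]
At $\mu=\mu_*$, Eq.~\eqref{eq:defect} gives $p(\beta,\mu_*)\leq\beta^{-1}+o(1)$.

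For a lower bound at $\mu^+$, fix $\eps'>0$. Take a configuration in a large cube whose density and $v_0$-energy per volume are close to $(\rho_1,e_1)$. Dilate it slightly and add an empty margin of width $r_0$. By continuity of $v_0$, we get a cube and a non-empty open set of $k$-particle configurations in it with two properties. They stay at distance more than $r_0$ from the boundary, and their density and energy per volume are within $\eps'$ of $(\rho_1,e_1)$.

Tile space with this cube and restrict the partition function to such configurations in every tile. As $\gamma\to0$, their tail energy per volume converges uniformly to $-\alpha/2$ times the squared density. Since $e_1-\frac\alpha2\rho_1^2=\mu_*\rho_1$, we obtain
\[
 p(\beta,\mu^+)\geq\rho_1(\mu^+-\mu_*)-C\eps'-o(1)-C(\eps')/\beta .
\]
Choose $\eps'$ small, then $\gamma_0$ small and $\beta_0$ large. The mean slope of $p$ on $[\mu_*,\mu^+]$ then exceeds $\rho_1/2$. So some $\mu<\mu^+$ has $s=1$ in Proposition~\ref{prop:gap}.

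By Eq.~\eqref{eq:stab} and convexity, $s=0$ for very negative $\mu$. The density is non-decreasing, and a convex function is differentiable outside a countable set. Hence there is $\mu_c<\mu^+$ such that $s=0$ below $\mu_c$ and $s=1$ between $\mu_c$ and $\mu^+$. Taking one-sided limits at $\mu_c$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}, part 2]
Let $\mu<\mu_c$ be a point of differentiability, and let $\mathcal C$ be the set of crowded blocks. By Eqs.~\eqref{eq:good} and~\eqref{eq:phase}, $\E|\mathcal C|\leq2\sqrt q\,|\T|$ for large $M$.

Condition on $\mathcal C$ and on the particles in these blocks. The remaining configuration $\omega'$ has a Gibbs law, restricted to configurations without crowded blocks. Its normalizing constant is at least $1$, the weight of the empty set. Its interaction with the conditioned particles is at least $-CV|\mathcal C|$. Jensen's inequality for $e^{|\omega'|}$ therefore gives
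\[
 \E|\omega|\leq C\beta V\,\E|\mathcal C|+\log\sum_{k\geq0}\frac{e^k}{k!}\int_{\text{no crowded block}}e^{-\beta(U-\mu k)}\dd u_1\cdots\dd u_k .
\]
Decompose configurations into clusters, joining particles at distance at most $1/\gamma$, and drop the constraints between different clusters. The logarithm is then bounded by the same sum over $k\geq1$, restricted to single clusters. By Cayley's formula, $e^k/k!$ times the volume of the set of $k$-particle clusters is at most $V|\T|C_\gamma^k$, where $C_\gamma$ does not depend on $\beta$.

Fix $K\geq0$. For $k\leq K$ and large $M$, a cluster does not wrap around the torus, so $U\geq E_k$. For $k>K$ we use Eq.~\eqref{eq:dilute}. Letting $M\to\infty$ and then $\mu\uparrow\mu_c$, we get
\begin{equation}\label{eq:gas}
 \rho_-\leq C\beta\sqrt q+\sum_{k=1}^KC_\gamma^ke^{-\beta(E_k-k\mu_c)}+\sum_{k>K}\bigl(C_\gamma e^{-c_*\beta}\bigr)^k .
\end{equation}
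From now on $\gamma$ is fixed and $\beta\to\infty$. The choice $K=0$ shows that $\rho_-\to0$.

Fix $\eps'>0$. By Eq.~\eqref{eq:stab}, $p(\beta,e_\infty)\leq1/\beta$. If $\mu_c\leq e_\infty-\eps'$, convexity gives $\rho_+\leq1/(\beta\eps')$, which is impossible for large $\beta$.

On the other hand, $v$ is right-continuous on $[\hc,\infty)$ and upper semicontinuous on $(\hc,\infty)$. By dilating a near-minimizer we find, for some $k$, an open set of $k$-particle configurations with $U\leq k(e_\infty+\eps'/2)$. Placing one of them in each tile of a sufficiently coarse grid shows that $\liminf p(\beta,e_\infty+\eps')>0$. If $\mu_c\geq e_\infty+\eps'$ for arbitrarily large $\beta$, convexity would keep $\rho_-$ away from $0$ along these $\beta$. Hence $\mu_c\to e_\infty$.

It follows that $\liminf(E_k-k\mu_c)\geq\nu^*$ for each $k$. Since $\nu^*\leq-e_\infty\leq C$ uniformly in $\gamma$, we have $\sqrt q\leq e^{-\beta\nu^*}$ if $\gamma_0$ is small enough. Choosing $K\geq\nu^*/c_*$ in Eq.~\eqref{eq:gas} gives $\rho_-\leq e^{-\beta\nu^*+o(\beta)}$.
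\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
For $1/\gamma>r_0$, Assumption~\ref{ass:min} holds with $b=1/\gamma$. The pressure is not differentiable at $\mu_c$, so
\[
 R^\may\leq e^{\beta\mu_c},\qquad\rho^\may\leq\rho_- .
\]
The free energy is affine on $[\rho_-,\rho_+]$ and not affine near $0$. By the identity theorem, $R^\vir\leq\rho_\sat\leq\rho_-$. Theorem~\ref{thm:cond} and Lemma~\ref{lem:lower} now give $\rho_\sat\to0$, (M), (D), (S), and the rate of $\rho_-$. They also give (V) if $\nu_1=\nu^*$. Otherwise $\nu_1>-e_\infty$, and (V) follows from Theorem~\ref{thm:general}.
\end{proof}

\appendix
\section{The mean-field variational problem}\label{app}

\begin{lemma}[Regular couplings]\label{lem:regular}
Under Assumption~\ref{ass:kac}, the infimum~\eqref{eq:mustar} is attained for every $\alpha>0$, and $\mu_*<e^0_\infty\leq0$. Almost every $\alpha>0$ is regular. For a pure hard core, every $\alpha>0$ is regular.
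\end{lemma}

\begin{proof}
The set $\mathcal K$ is closed. On it $\rho$ is bounded and $e\geq e^0_\infty\rho$. The ground states of $v_0$ show that $(a^{-d},a^{-d}e^0_\infty)\in\mathcal K$. Hence $\mu_*\leq e^0_\infty-\alpha a^{-d}/2$, and the infimum can be restricted to $\rho\geq a^{-d}$ and bounded $e$. So it is attained.

As a function of $\alpha\in\R$, $\mu_*$ is concave and Lipschitz. By Alexandrov's theorem it has a second order Taylor expansion at almost every point. At such an $\alpha>0$ its derivative is $-\rho_1/2$, and for some $C>0$,
\[
 \mu_*(\alpha+t)\geq\mu_*(\alpha)-t\rho_1/2-Ct^2\quad\text{for all }t\in\R .
\]
For $(\rho,e)\in\mathcal K$ with $\rho>0$, the left side is at most $e/\rho-(\alpha+t)\rho/2$. Therefore
\[
 \frac e\rho-\frac\alpha2\rho-\mu_*(\alpha)\geq\frac t2(\rho-\rho_1)-Ct^2 .
\]
The choice $t=(\rho-\rho_1)/(4C)$ gives Eq.~\eqref{eq:regular}. For $\rho=0$ that inequality only says $e\geq0$.

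For a pure hard core, $\mathcal K=[0,\rho_\mathrm{cp}]\times\{0\}$, where $\rho_\mathrm{cp}$ is the close-packing density. Then $\mu_*=-\alpha\rho_\mathrm{cp}/2$. The left side of Eq.~\eqref{eq:regular} equals $\frac\alpha2\rho(\rho_\mathrm{cp}-\rho)$, so we may take $c=\alpha/(2\rho_\mathrm{cp})$.
\end{proof}

\end{document}
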